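# Invariant tori fill phase space up to measure O(ε) for every analytic perturbation of a convex Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnold, Kozlov and Neishtadt conjectured that, in a generic analytic nearly-integrable system with at least three degrees of freedom, the set free of invariant tori has measure of the order ε of the perturbation. The best upper bound so far was $\varepsilon|\log\varepsilon|^c$, for generic perturbations independent of the actions. We prove the bound $C\varepsilon$ for $h(y)+\varepsilon f(y,x)$, with $h$ convex or quasi-convex and $f$ an arbitrary real-analytic function. For generic natural systems we show that the complement of the primary and secondary tori has measure exactly of order ε. The main tool is a twist theorem that needs no Morse condition.

## Introduction

When an analytic, non-degenerate integrable Hamiltonian is perturbed by a term of size ε, the tori that survive as graphs over the angles leave out a set of measure $O(\sqrt\varepsilon)$ [Ne, P1]. Much of this set lies near simple resonances, where the perturbation creates new, secondary tori. Near a double resonance, on a set of measure of order ε, a rescaling removes the small parameter altogether. This led Arnold, Kozlov and Neishtadt [AKN, p. 285] to conjecture that, generically and for $n\ge3$, the non-torus set has measure of order ε.

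Medvedev, Neishtadt and Treschev [MNT] obtained an $O(\varepsilon)$ estimate inside one resonant zone, away from separatrices and from zeros of the twist. The first global result is due to Biasco and Chierchia [BC2]. For $\frac12|y|^2+\varepsilon f(x)$ they bound the non-torus set by $C\varepsilon|\log\varepsilon|^{11n+4}$. They assume a lower bound on the Fourier coefficients of $f$, and that all its one-dimensional Fourier projections are Morse functions with distinct critical values. An extension to $h(y)+\varepsilon f(x)$, with $h$ convex and $f$ generic, is outlined in [BBCZ], again with a logarithm. The first three open problems of [BC2] concern action-dependent perturbations, non-generic potentials, and the removal of the logarithm.

This paper obtains the bound $C\varepsilon$ with no logarithm, no genericity, and arbitrary dependence on the actions, for convex or quasi-convex $h$.

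The general plan is that of [BC2]: average, pass to the action-angle variables of the secular system, estimate the sub-levels of the twist, and apply a KAM theorem. Three things are done differently.

First, the Fourier cut-off depends on the point. At distance about $\rho\sqrt\varepsilon$ from the double resonances we average up to order $\rho^\alpha$. This region has measure $O(\varepsilon\rho^2)$, so a relative loss $\rho^{-2-c}$ can be summed over dyadic ρ. This removes the logarithm.

Second, an arbitrary secular potential may be degenerate, so expansions at separatrices are not available. We continue the period of an oscillation to complex energies instead. If the period stayed almost constant, Abel's inversion formula would force a turning point to describe a curve that meets its own translate by $2\pi$. Periodicity forbids this. Hence the twist is not small at some complex energy, and we carry this information back to the real domain.

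Third, the cost of carrying it back is governed by the number $N$ of critical points of the potential in a strip. We show that $N$ is an arbitrarily small multiple of $\log\rho$ whenever the resonance is large enough to matter.

## 1. Results, remarks and open problems

Let $n\ge2$ and $\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$. Norms of vectors are Euclidean.

- A *maximal KAM torus* is an analytically embedded invariant $n$-torus on which the flow is analytically conjugate to a linear flow with Diophantine frequency.
- Its *rank* is the rank of the map induced on fundamental groups by the projection $(y,x)\mapsto x$. Primary tori have rank $n$. The secondary tori at simple resonances have rank $n-1$.
- For a compact set $B\subset\mathbb R^n$, we write $\mathcal N_\varepsilon$ for the set of points of $B\times\mathbb T^n$ that lie on no maximal KAM torus of rank at least $n-1$. It contains the non-torus set. As in [BC2], the tori may leave $B\times\mathbb T^n$ slightly.

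### Main results

**Theorem 1.1.** *Let $h$ be real-analytic near $B$, let $\omega=\partial h$, and assume*
$$\partial^2h(y)X\cdot X>0\qquad\text{for all }y\in B\text{ and all }X\ne0\text{ with }\omega(y)\cdot X=0. \tag{1}$$
*Let $f$ be any real-analytic function near $B\times\mathbb T^n$. Then there is $C=C(h,f,B)$ such that, for $H=h(y)+\varepsilon f(y,x)$,*
$$\operatorname{meas}\mathcal N_\varepsilon\le C\varepsilon\qquad\text{for all }0<\varepsilon\le1 .$$

Rescaling the actions gives the following.

**Corollary 1.2.** *For every real-analytic $f$ on $\mathbb T^n$ and all $R\ge1$, the points with $|y|\le R$ that lie on no maximal KAM torus of $\frac12|y|^2+f(x)$ have measure at most $C_fR^{n-2}$. For $n=2$, the non-torus set of the whole phase space has finite measure.*

The order ε in Theorem 1.1 is optimal.

**Theorem 1.3.** *Let $B$ be the closed unit ball and $s>0$. Consider the Banach space of real zero-average potentials with norm $\sup_k|f_k|e^{s|k|_1}$. For $f$ in an open and dense subset, $H=\frac12|y|^2+\varepsilon f(x)$ satisfies, with $c>0$,*
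$$c\,\varepsilon\le\operatorname{meas}\mathcal N_\varepsilon\le C\varepsilon\qquad\text{for all small }\varepsilon .$$

### Remarks

(R1) Condition (1) holds if $\partial^2h>0$, and then ω may vanish. Theorem 1.1 covers, for instance, all natural systems with trigonometric polynomial potentials.

(R2) For their generic class, Biasco and Chierchia also prove that the non-torus set is exponentially small outside a larger neighbourhood of the double resonances. We do not claim this for arbitrary $f$.

### Open problems

(i) The lower bound in Theorem 1.3 comes from tori of rank $n-2$. We do not prove a lower bound for the complement of the tori of *all* ranks. That half of the conjecture (problem (iv) of [BC2]) remains open.

(ii) Can $C$ be chosen uniformly for $f$ in a bounded set of analytic functions? Uniformity is lost only in Lemma 3.1(i).

(iii) What happens if $h$ is only Kolmogorov non-degenerate?

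## 2. Preliminaries

### 2.1 Reductions

By (1), $e^{ah}$ has positive definite Hessian on $B$ for large $a$. The Hamiltonians $H$ and $e^{aH}$ have the same maximal KAM tori. We may also cover $B$ by finitely many small balls, rescale ε, and take ε small. We therefore assume:

- $B$ is a ball of small radius δ, and $\partial^2h$ is positive definite on a fixed larger ball;
- $H=h+\varepsilon f+O(\varepsilon^2)$ and $|f|\le\frac14$, for $y$ in a fixed complex neighbourhood of that ball and $|\operatorname{Im}x|<32s$, where $0<s\le1$.

The letters $C,c$ denote positive constants independent of ε and of the indices $\rho,k$ below. Put
$$\tau=n+1,\qquad\alpha=\frac1{4n+4},\qquad C_0=4\sup|\partial^2h|+2 .$$

### 2.2 Cells and levels

Choose a maximal $\sqrt\varepsilon$-separated subset of $B$. The balls of radius $\sqrt\varepsilon$ about its points are the *cells*. They cover $B$ with bounded overlap. For a cell with centre $y_0$, set
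$$\operatorname{Res}(\rho)=\{\ell\in\mathbb Z^n:\ 0<|\ell|\le\rho^\alpha,\ |\omega(y_0)\cdot\ell|<\sqrt\varepsilon\,\rho\,|\ell|^{-\tau}\}.$$
The *level* of the cell is the largest $\rho\in2^{\mathbb Z}$ for which $\operatorname{Res}(\rho)$ spans at most a line. Testing with two basis vectors gives
$$\tfrac12\le\rho\le C\varepsilon^{-1/2}. \tag{2}$$
Let Λ be the set of integer vectors in this span, so that $\Lambda=\{0\}$ or $\Lambda=\mathbb Zk$ with $k$ primitive. In the second case the cell is called *$k$-resonant* if $|\omega(y_0)\cdot k|\le C_0\sqrt\varepsilon|k|$.

**Lemma 2.1.** *The cells of level at most ρ have total volume at most $C\varepsilon\rho^2$. The $k$-resonant cells of level ρ have total volume at most $C|k|\varepsilon\rho$.*

*Proof.* Independent integer vectors satisfy $|\ell\wedge\ell'|\ge1$, and ω is bi-Lipschitz. Hence the points near $B$ with $|\omega\cdot\ell|\le a$ and $|\omega\cdot\ell'|\le a'$ have measure at most $Caa'$.

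For a cell of level at most ρ, the set $\operatorname{Res}(2\rho)$ contains two independent vectors. Each satisfies $|\omega\cdot\ell|\le C\sqrt\varepsilon\rho|\ell|^{-\tau}$ on the whole cell, because $|\ell|^{\tau+1}\le2\rho$. Summing over pairs proves the first claim. For the second, pair $k$ with one of these two vectors that is independent of it. ∎

### 2.3 Averaging

Put $y=y_0+\sqrt\varepsilon Y$, $\mathsf H=(H-h(y_0))/\varepsilon$ and $\mathsf h=(h-h(y_0))/\varepsilon$. This changes the flow only by a constant rescaling of time. Let $\pi_\Lambda$ be the projection onto the Fourier modes in Λ.

**Lemma 2.2.** *Fix $R_0$. Let $\Lambda\subset\mathbb Z^n$ be a subgroup, and let ρ be large and satisfy (2). Suppose $|\omega(y_0)\cdot\ell|\ge\sqrt\varepsilon\rho|\ell|^{-\tau}$ for all $\ell\notin\Lambda$ with $|\ell|\le\rho^\alpha$. Then on $|Y|<R_0$, $|\operatorname{Im}x|<16s$ there is a real-analytic symplectic embedding $\Psi=\mathrm{id}+O(1/\rho)$ such that*
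$$\mathsf H\circ\Psi=\bar{\mathsf H}+f_*,\qquad\bar{\mathsf H}=\mathsf h(Y)+(\pi_\Lambda f)(y_0+\sqrt\varepsilon Y,x)+g(Y,x),$$
$$g=\pi_\Lambda g,\qquad|g|\le C\rho^{-2},\qquad|f_*|\le\exp(-\rho^{\alpha/2}).$$

This is a variant of the usual resonant normal form [P2]. It matters that no power of the cut-off appears in the bound on $g$, so we give the proof in the Appendix.

### 2.4 Action-angle variables and a KAM theorem

**Lemma 2.3.** *Let $F(p_1,\hat p,q_1)$ be real-analytic and $2\pi$-periodic in $q_1$, with $\hat p\in\mathbb R^{n-1}$, and let $R\ge2$. For some $\hat p$, let Γ be a periodic orbit in the $(p_1,q_1)$-cylinder, of period at most $R$, on which $|\partial_{(p_1,q_1)}F|\ge1/R$. Assume that $F$ is holomorphic and bounded by $R$ in the complex $1/R$-neighbourhood of Γ, in all variables.*

*Then the action-angle map, with actions $(\frac1{2\pi}\oint p_1dq_1,\hat p)$, is holomorphic on the complex $R^{-C}$-neighbourhood of the corresponding torus $\{I_0\}\times\mathbb T^n$. It maps this neighbourhood into the complex $1/R$-neighbourhood of $\Gamma\times\mathbb T^{n-1}$. Here $C=C(n)$.*

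The proof is in the Appendix. The next statement is a simplified form of [BC1, Theorem 1]; see also [BC2, Theorem 5.1].

**Theorem 2.4.** *Let $R\ge2$ and let $D\subset\mathbb R^n$ be any set of diameter at most $R$. Let $\mathsf e(I)+F(I,\varphi)$ be real-analytic on the complex $1/R$-neighbourhood of $D\times\mathbb T^n$. Assume $|\partial^2\mathsf e|\le R$ there and $|\det\partial^2\mathsf e|\ge1/R$ on $D$. There is $C=C(n)$ such that, if $\sup|F|\le R^{-C}$, then maximal KAM tori that are graphs over $\mathbb T^n$ cover $D\times\mathbb T^n$ up to measure $R^C(\sup|F|)^{1/2}$.*

### 2.5 Sub-levels of holomorphic functions

We use the classical estimates of Jensen and Cartan [Le] and their version in several variables [Br].

**Lemma 2.5.** *Let $\mathcal K$ be a compact subset of a domain $\Omega\subset\mathbb C^d$. Let $F$ be holomorphic on Ω, with $|F|\le1$ and $\max_{\mathcal K}|F|\ge e^{-M}$, where $M\ge1$. Then, with constants depending only on $\mathcal K$ and Ω:*

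*(i) the set $\{|F|\le\xi\}\cap\mathcal K\cap\mathbb R^d$ has measure at most $C\xi^{c/M}$;*

*(ii) if $d=1$, then $F$ has at most $CM$ zeros in $\mathcal K$, and $\{|F|\le\xi\}\cap\mathcal K$ is covered by discs of total diameter at most $C\xi^{c/M}$.*

## 3. The secular system at a simple resonance

Write $\Pi_r=\{q\in\mathbb C:|\operatorname{Im}q|\le r\}$, and let $\|\cdot\|$ be the sup norm on $\Pi_{8s}$.

Suppose that a $k$-resonant cell exists, and put $\hat k=k/|k|$. Let $B_k\subset k^\perp$ be the closed ball of radius $2\delta$ about the projection of the centre of $B$. Since $\partial^2h\,\hat k\cdot\hat k\ge c$ and δ is small, the equation $\omega(y)\cdot k=0$ has a unique solution $y_k(w)\in w+\mathbb Ck$ near $B$. It is holomorphic for $w$ in the complex δ-neighbourhood of $B_k$. Define
$$F_k(w,q)=\sum_{j\ne0}f_{jk}(y_k(w))\,e^{ijq}.$$
By the decay of the Fourier coefficients,
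$$\|\partial_w^iF_k(w)\|\le Ce^{-8s|k|}\qquad(i=0,1,2) \tag{3}$$
on the complex $\delta/2$-neighbourhood of $B_k$. The next lemma is proved in the Appendix.

**Lemma 3.1.** *(i) For each $k$ there is $C_k$ such that $\|F_k(w)\|\le C_k\max_{q\in\mathbb R}|F_k(w,q)|$ for all $w\in B_k$.*

*(ii) Let $\phi_k=e^{-s|k|}+\|\partial_wF_k\|\,\|F_k\|^{-1/4}$, with the convention $0/0=0$. Then $\int_{B_k}\phi_k\,dw\le Ce^{-s|k|}$.*

Consider a $k$-resonant cell of large level ρ. Apply Lemma 2.2 with $R_0$ large, depending only on $h$ and $s$. Write $q=k\cdot x$ and $Y=p\hat k+J$ with $J\in k^\perp$. Then $J$ is a first integral of $\bar{\mathsf H}(p,J,q)$. Let $w_0$ be the projection of $y_0$ to $k^\perp$, and put
$$\mu=C(\sqrt\varepsilon+\rho^{-2})\le C/\rho .$$

**Lemma 3.2.** *For complex $|J|\le4$ and $|\operatorname{Im}q|<16s|k|$, the function $p\mapsto\bar{\mathsf H}$ has a unique critical point $p_*(J,q)$ in $|p|<R_0/2$. Write its critical value as $h_0(J)+V(J,q)$, where $V$ has zero average in $q$. Then:*

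*(i) $V(J,q)=F_k(w_0+\sqrt\varepsilon J,q)+O(\rho^{-2})$, and $|V|\le1$.*

*(ii) $|\partial^2h_0-A|\le\mu$ for a constant matrix $A$ with $|A|,|A^{-1}|\le A_0$, where $A_0$ depends only on $h$.*

*(iii) Let $a_k=\frac12\partial^2h(y_0)\hat k\cdot\hat k$. For $|u|\le20s^{-2}$, the two roots $p$ of $\bar{\mathsf H}=h_0+V+u$ differ by $2a_k^{-1/2}G(u,J,q)\sqrt u$, where $G$ is real-analytic and $|G-1|\le\mu$.*

*Proof.* We have
$$\bar{\mathsf H}=\varepsilon^{-1/2}\omega(y_0)\cdot Y+\tfrac12\partial^2h(y_0)Y\cdot Y+(\pi_\Lambda f)(y_0,x)+O(\mu), \tag{4}$$
and the coefficient of $p$ in the linear term is at most $C_0$ in modulus. The implicit function theorem gives $p_*$ for $|J|\le5$. Cauchy estimates then give (ii), with $A$ a Schur complement of $\partial^2h(y_0)$.

The critical point $p_0(J)$ of $p\mapsto\mathsf h$ corresponds to $y=y_k(w_0+\sqrt\varepsilon J)$, and $p_*-p_0=O(\mu)$. So the values of $\bar{\mathsf H}$ at $p_*$ and $p_0$ differ by $O(\mu^2)=O(\rho^{-2})$. As $|F_k|\le\frac12$, this proves (i).

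Finally, $\bar{\mathsf H}-h_0-V=(p-p_*)^2(a_k+O(\mu))=:P^2$. Solve for $p$ as a holomorphic function of $P$ and take the odd part. This gives (iii). ∎

For real $J$, put $\nu=\nu(J)=\max_{q\in\mathbb R}|V(J,q)|$. Since $V$ has zero average and is bounded by 1 on a strip of half-width $16s|k|$,
$$\nu\le Ce^{-16s|k|}. \tag{5}$$

**Lemma 3.3.** *For each $\beta\in(0,\frac12]$ there is $C_\beta\ge1$, independent of the cell, such that $\nu\ge\rho^{-2-\beta}$ implies*
$$\|V(J,\cdot)\|\le e^N\nu,\qquad N:=\beta\log(1/\nu)+C_\beta .$$

*Proof.* The three lines theorem gives $\|V\|\le\nu^{1-1/(2|k|)}$. This suffices when $|k|\ge1/(2\beta)$. For the finitely many other $k$, Lemmas 3.1(i) and 3.2(i) give $\|V\|\le C(\nu+\rho^{-2})$. Moreover $\rho^{-2}\le\nu^{2/(2+\beta)}\le\nu^{1-\beta}$. ∎

## 4. Twist without Morse conditions

This section is independent of Section 3. Its constants depend only on $n$, $s$ and $A_0$.

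### Statement of the Twist Theorem

Let $h_0(J)$, $V(J,q)$ and $G(u,J,q)$ be real-analytic and $2\pi$-periodic in $q$. Assume they are holomorphic for $|J|\le1$ in $\mathbb C^{n-1}$, $q\in\Pi_{8s}$ and $|u|\le20s^{-2}$. Let $V_0=V(0,\cdot)$ have zero average, and put $\nu=\max_{\mathbb R}|V_0|$.

Fix a real $E_0$ and a bounded component $(q_-,q_+)$ of $\{q\in\mathbb R:V_0<E_0\}$. For $(E,J)$ near $(E_0,0)$, let
$$S(E,J)=2\int G(u,J,q)\sqrt u\,dq,\qquad u=E-V(J,q),$$
where the integral runs between the zeros of $u$ near $q_\pm$. The energy as a function of the actions is $\mathsf e(I,J)=h_0(J)+E$, where $I=S(E,J)$.

**Theorem 4.1.** *There are constants $C_*\ge2$ and $C$ with the following property. Let $1\le N\le L$, $\eta\ge e^{-L}$ and $\mu\le\min\{e^{-C_*N},\eta/\nu\}$. Assume*
$$\|V_0\|\le\min\{1,e^N\nu\},\qquad|\partial_JV|\le\eta,\qquad|G-1|\le\mu,\qquad|\partial^2h_0-A|\le\mu,$$
*where $A$ is constant and $|A|,|A^{-1}|\le A_0$. Assume also that $E_0$ is at distance at least*
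$$\lambda:=e^{C_*N}\eta^2$$
*from all critical values of $V_0$ on $\Pi_{4s}$. Then:*

*(i) $|E_0-V_0|+|V_0'|\ge e^{-CL}$ on $[q_-,q_+]$, and $c\le\partial_ES(E_0,0)\le e^{CL}$.*

*(ii) With $M=(2L/N)^{CN}$, for all $0<\xi<1$,*
$$\operatorname{meas}\{(E,J)\in\mathbb R^n:\ |E-E_0|,|J|\le e^{-CL},\ |\det\partial^2\mathsf e|\le\xi\}\le C\xi^{1/M}.$$

The proof has five steps. Step 1 controls the inverse branches of the potential, and Step 2 chooses a path of complex energies. Step 3 shows that the period varies along this path. Step 4 deduces that the twist is not small at some complex point. Step 5 returns to the real domain.

### Proof of the Twist Theorem

Put $v=V_0-E_0$, and use $z=E-E_0$ as the energy variable. Let Σ be the set of critical values of $v$ on $\Pi_{4s}$. We have $|E_0|\le\nu$, hence $\lambda\le2\nu$. Since $\max_{\mathbb R}|v'|\ge\nu/\pi$, Lemma 2.5(ii) gives
$$\#\Sigma\le CN. \tag{6}$$
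We write $\mathbb D(z,r)$ for the open disc.

**Step 1. Inverse branches.**

**Lemma 4.2.** *There are constants $C_1$ and $c_1\le1$, and a set $\Sigma'\supset\Sigma$ of at most $CN$ points, with the following property. Put $r_*=\nu e^{-C_1N}$, and call a set **small** if it lies in a disc*
$$\mathbb D\big(z,\max\{r_*,\ c_1\operatorname{dist}(z,\Sigma')\}\big).$$
*If $X\subset\Pi_{4s}$ is connected and $v(X)$ is small, then $\operatorname{diam}X<s$.*

*Proof.* Suppose first that $v(X)\subset\mathbb D(z,r_*)$. Then $\|v-z\|\le5e^N\nu$ and $\max_{\mathbb R}|v-z|\ge\nu/2$. The claim follows from Lemma 2.5(ii) if $C_1$ is large.

Next, let $P$ be a Fourier truncation of $v$, of degree at most $CN$, with $|v-P|\le r_*$ on $\Pi_{4s}$. Let $\Sigma'$ consist of Σ and all complex critical values of $P$. Put $R=\operatorname{dist}(z,\Sigma')$ and suppose $c_1R\ge r_*$. Then $P(X)\subset\mathbb D(z,2c_1R)$.

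A non-constant real trigonometric polynomial is a proper map $\mathbb C/2\pi\mathbb Z\to\mathbb C$. So $X$ lies in the image of a univalent inverse branch of $P$ defined on $\mathbb D(z,R)$. This image contains no two points that differ by $2\pi$. By Koebe's quarter theorem, the branch has derivative at most $8\pi/R$ on $\mathbb D(z,R/2)$. Hence $\operatorname{diam}X\le32\pi c_1<s$ for small $c_1$. ∎

Consequently, a path in a small set that avoids Σ can be lifted through $v$ from any initial preimage in $\Pi_{3s}$, and the lift has diameter less than $s$. In particular, an inverse branch taking a value in $\Pi_{3s}$ extends to any small disc free of Σ.

Put $\lambda_1=\min\{\lambda,r_*\}$, so that $\lambda_1\ge\frac12e^{-C_1N}\lambda\ge e^{-CL}$. The points $q_\pm$ extend to univalent branches $q_\pm(z)$ of $v^{-1}$ on $\mathbb D(0,\lambda_1)$. They satisfy $|q_\pm'|\le C/\lambda_1$ on $\mathbb D(0,\lambda_1/2)$. By monotonicity, every point of $(q_-,q_+)$ with $v>-\lambda_1$ belongs to one of these two branches. This proves the first inequality in (i).

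It also gives the upper bound in
$$8\pi s\,\|V_0\|^{-1/2}\le T_0:=\int_{q_-}^{q_+}\frac{dq}{\sqrt{-v}}\le C\lambda_1^{-1/2}. \tag{7}$$
The lower bound follows from $-v\le\frac12\max_{\mathbb R}|v''|\,(q-q_-)(q_+-q)$ and a Cauchy estimate.

**Step 2. A path of complex energies.**

Let $\theta_0=s/200$ and $t_0=(40/T_0)^2$. Take $\theta\in[\theta_0/2,\theta_0]$ and $t\in[t_0,2t_0]$. By (7),
$$t\le6s^{-2}\min\{1,e^N\nu\}. \tag{8}$$
Let γ follow the ray $\arg z=\theta$ from $0$ to the line $\operatorname{Re}z+\operatorname{Im}z=t$, and then follow this line down to $t$. All directions of the curve $(-\infty,0]\cup\gamma$ lie in an angle smaller than $\pi/3$. So, along this curve, the distance from any of its points increases as one moves away, and is comparable to arc length.

Put $d(z)=\min\{\operatorname{dist}(z,\Sigma'),|z|/2\}$. We can choose $\theta$ and $t$ so that
$$d(z)\ge\frac{c|z|}N\ \text{ on }\gamma,\qquad\int_\gamma\Big(\frac1{d(z)}-\frac2{|z|}\Big)|dz|\le CN. \tag{9}$$
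To see this, choose them uniformly at random. For $\zeta\in\Sigma'\setminus\{0\}$, let $\delta_\zeta=\operatorname{dist}(\zeta,\gamma)/|\zeta|$. The probability that $\delta_\zeta<a$ is at most $Ca$. The integral of $|z-\zeta|^{-1}$ over the part of γ where $|z-\zeta|<|z|/2$ is at most $C\log(2+1/\delta_\zeta)$, which has bounded mean. A union bound and Markov's inequality give (9).

**Step 3. The period is not constant.**

Continue $q_\pm(z)$ along γ for as long as they stay in $\Pi_s$. They are not real when $z$ is not real, and $\pm q_\pm'(0)>0$. Hence
$$\operatorname{Im}q_+(z)\ge0\ge\operatorname{Im}q_-(z). \tag{10}$$
Let $b(z)=q_+(z)-q_-(z)$. With principal square roots and integration along γ, the continued period integral is
$$\mathsf T(z)=\int_{q_-(0)}^{q_+(0)}\frac{dq}{\sqrt{z-v(q)}}+\int_0^z\frac{b'(\zeta)\,d\zeta}{\sqrt{z-\zeta}},\qquad\mathsf T(0)=T_0 .$$

**Lemma 4.3.** *Let $\kappa=e^{-C_2N}$ with $C_2$ large. There is an initial arc $\gamma_*$ of γ, ending at a point $z_*$, on which $q_\pm\in\Pi_s$ and $|\mathsf T-T_0|\le\kappa T_0$, and such that $|\mathsf T(z_*)-T_0|=\kappa T_0$. Moreover,*
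$$|\operatorname{Im}q_\pm(z)|\le CT_0|z|^{1/2}\quad\text{on }\gamma_*. \tag{11}$$

*Proof.* We use Abel's inversion, as in [LL, §12]. Integrate $\mathsf T(\zeta)(z-\zeta)^{-1/2}$ from $0$ to $z$ and exchange the integrals. This gives
$$\int_0^z\frac{\mathsf T(\zeta)\,d\zeta}{\sqrt{z-\zeta}}=2\int_{q_-(0)}^{q_+(0)}\arctan\sqrt{\frac z{-v}}\;dq+\pi\big(b(z)-b(0)\big).$$
So, as long as $|\mathsf T-T_0|\le\kappa T_0$,
$$|b(z)-b(0)-W(z)|\le C\kappa T_0|z|^{1/2}\le C\kappa, \tag{12}$$
where
$$W(z)=\frac2\pi\int_{q_-(0)}^{q_+(0)}\Big(\sqrt{\frac z{-v}}-\arctan\sqrt{\frac z{-v}}\Big)dq .$$
The identity $a-\arctan a=\int_0^1\frac{a^3r^2}{1+a^2r^2}\,dr$ shows that, on γ,
$$0\le\arg W\le\tfrac32\theta_0,\qquad|W(z)|\le\tfrac2\pi T_0|z|^{1/2}<40 .$$
Together with (10) and (12), this gives (11) and $|\operatorname{Im}q_\pm|\le s/2$. The continuation therefore cannot stop before $|\mathsf T-T_0|$ reaches $\kappa T_0$.

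Suppose that this value is never reached. Then (12) holds at $z=t$. There $W$ is real and, since $b(0)\le2\pi$,
$$W(t)\ge\tfrac2\pi T_0\sqrt t-b(0)\ge\tfrac{80}\pi-2\pi>6\pi .$$
Hence $|\operatorname{Im}q_\pm(t)|\le C\kappa$, and one of the turning points has moved outwards by more than $2\pi$. By symmetry, assume $\operatorname{Re}q_+(t)>q_+(0)+2\pi$.

Extend the curve $q_+(\gamma)$ by the vertical segment from $q_+(t)$ to the real axis. The extended curve and its translate by $2\pi$ lie in the closed upper half-plane, and their real endpoints interlace. So they meet. The extended curve thus contains two points that differ by $2\pi$, and $v$ takes the same value at both.

These points cannot both lie on $q_+(\gamma)$, because $v(q_+(z))=z$. They cannot both lie on the vertical segment either. So one of them is some $q_+(z_1)$ and the other is on the segment. It follows that
$$|z_1-t|\le Ce^N\nu\kappa<r_*$$
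if $C_2$ is large. The arc of γ from $z_1$ to $t$ is then small, and Lemma 4.2 gives $|q_+(z_1)-q_+(t)|<s\le1$. But the real parts of these two points differ by $2\pi$, a contradiction. ∎

**Step 4. A complex point with twist.**

Put $r(z)=c_2(|z|+\lambda_1)/N$ with $c_2$ small. We claim that, for $z\in\gamma_*$, the branches $q_\pm$ map $\mathbb D(z,2r(z))$ into $\Pi_{2s}$ and satisfy there
$$|q_\pm'|\le CNT_0(|z|+\lambda_1)^{-1/2}. \tag{13}$$

Suppose $|z|\le\lambda_1/4$. By Koebe's distortion theorem, $|q_\pm'|$ is comparable to $|q_\pm'(0)|$ on $\mathbb D(0,\lambda_1/2)$. Also
$$T_0\ge\int_{-\lambda_1/2}^0|q_\pm'(\zeta)|\,|\zeta|^{-1/2}d\zeta\ge c|q_\pm'(0)|\sqrt{\lambda_1},$$
which gives (13).

If $|z|>\lambda_1/4$, then by (9) the branches extend to $\mathbb D(z,c_1d(z))\supset\mathbb D(z,4r(z))$. On the first segment of γ the latter disc lies in the upper half-plane. There $\pm\operatorname{Im}q_\pm$ is a positive harmonic function, so (13) follows from (11) and Harnack's inequality. On the second segment $T_0|z|^{1/2}\ge1$, and a Cauchy estimate suffices.

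Join $q_-(z)$ to $q_+(z)$ by following the two traced curves and the real interval between them. The points of this arc where $|z-v|<r(z)$ form two terminal pieces. Remove them. Let $\mathcal C_z$ be the closed contour that runs along the remaining arc, goes round $q_+(\partial\mathbb D(z,r(z)))$, runs back, and goes round $q_-(\partial\mathbb D(z,r(z)))$.

Then $\mathcal C_z\subset\Pi_{2s}$, the root $\sqrt{z-v}$ returns to its initial value along $\mathcal C_z$, and
$$|z-v|\ge r(z)\ \text{ on }\mathcal C_z,\qquad\oint_{\mathcal C_z}\frac{dq}{2\sqrt{z-v}}=\mathsf T(z),\qquad\oint_{\mathcal C_z}\frac{|dq|}{|z-v|^{1/2}}\le CNT_0. \tag{14}$$
For the last bound, the real interval contributes at most $2T_0$, because $\operatorname{Re}z\ge0$. For the rest, use (13) and $\int_0^z|\zeta|^{-1/2}|z-\zeta|^{-1/2}|d\zeta|\le C$. In particular $\mathcal C_z$ has length at most $e^{CL}$.

The formula $S=\oint_{\mathcal C_z}G\sqrt u\,dq$ continues $S$ along $\gamma_*$. It is holomorphic at the points $(z',J)$ with $|z'-z|+\eta|J|\le r(z)/2$ and $|J|\le1$. By (8), $u$ stays at distance at least 1 from the boundary of its allowed disc, and $|u|\le Ce^N\nu$.

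Write $T=\partial_zS$ and $\sigma=e^{C_3N}\eta$. We will fix $C_3$ first and then take $C_*$ much larger. Then $\sigma\le\frac12$ and
$$\eta\sigma/r(z)\le CNe^{(C_1+C_3-C_*)N}\le\tfrac18 .$$
Differentiate under the integral, and use (14) and $\mu\nu\le\eta$. For $z\in\gamma_*$ and $|J|\le\sigma$ we obtain
$$|T(z,J)-\mathsf T(z)|\le CNT_0\Big(\mu+\frac{\eta\sigma}{r(z)}\Big)\le\frac{\kappa T_0}{10},\qquad|\partial_JS(z,J)|\le CNe^NT_0\,\eta. \tag{15}$$
With (7), this completes the proof of (i).

The frequencies of $\mathsf e$ are $1/T$ and $\hat\omega=\partial h_0-\partial_JS/T$. Therefore
$$\det\partial^2\mathsf e=-T^{-2n-1}\Delta,\qquad\Delta:=T^{2n-2}\det\frac{\partial(T,\hat\omega)}{\partial(z,J)}. \tag{16}$$
The function Δ is a polynomial in $\partial^2h_0$ and the first and second derivatives of $S$. By Cauchy estimates,
$$|\Delta(z',J)|\le e^{CL}\qquad\text{for }z\in\gamma_*,\ |z'-z|\le r(z)/4,\ |J|\le\sigma/2. \tag{17}$$

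By (15), $|\partial_JS/T|\le CNe^{(1-C_3)N}\sigma$. For large $C_3$, it follows that $|\partial_J\hat\omega-A|\le1/(2A_0)$ on $|J|\le\sigma/2$. The contraction principle gives a unique solution $J(z)$ of $\hat\omega(z,J)=\partial h_0(0)$ with $|J(z)|\le\sigma/4$. It is analytic along $\gamma_*$, and
$$\frac d{dz}T(z,J(z))=\frac{\Delta}{T^{2n-2}\det\partial_J\hat\omega}.$$
By Lemma 4.3 and (15), $T(z,J(z))$ changes by at least $\kappa T_0/2$ between the ends of $\gamma_*$. This arc has length at most $C$, and $|T|\ge c$ on it. So there is $z^\sharp\in\gamma_*$ with
$$|\Delta(z^\sharp,J(z^\sharp))|\ge e^{-CL}. \tag{18}$$

**Step 5. Return to the real domain.**

A chain of discs in the $z$-plane could need about $L$ steps, which is too many. We use discs in the variable $\log z$.

Let $r_1=r(0)/10$. Let $\gamma'$ be the arc of $\gamma_*$ on which $r_1\le|z|\le|z^\sharp|$; it may be empty. Let $m(z)$ be the distance from $\log|z|$ to the set
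$$(-\infty,\log r_1]\ \cup\ \{\log|\zeta|:\zeta\in\Sigma\}\ \cup\ [\log r_*,\infty),$$
and put
$$\varrho(z)=\max\Big\{\frac{m(z)}4,\ \frac{c_1d(z)}{8|z|}\Big\}.$$

**Lemma 4.4.** *There is $r_0=e^{-CL}$ such that, for $z_1\in\gamma'$ and $|J|\le r_0$, the germ $a\mapsto\Delta(z_1e^a,J)$ extends holomorphically to $|a|<\varrho(z_1)$ and is bounded there by $e^{CL}$.*

*Proof.* Let $\chi(x)=\max\{0,1-2|x|\}$, $m=m(z_1)$ and $R=c_1d(z_1)$. According to whether the first or the second term realises $\varrho(z_1)$, define
$$\psi_a(\zeta)=\zeta\exp\Big(a\,\chi\big(m^{-1}\log|\zeta/z_1|\big)\Big)\qquad\text{or}\qquad\psi_a(\zeta)=\zeta+z_1(e^a-1)\,\chi\big(|\zeta-z_1|/R\big).$$
In the coordinate $\log\zeta$, respectively ζ, this is the identity plus a $\frac12$-Lipschitz map. So $\psi_a$ is a homeomorphism of $\mathbb C$ with bi-Lipschitz constant at most $e^{CL}$, and $\psi_a(z_1)=z_1e^a$.

It is the identity outside the set $X=\{|\log|\zeta/z_1||\le m/2\}$, respectively $X=\{|\zeta-z_1|\le R/2\}$. In the first case $m\ge c/N$, by (9). Hence, in both cases, an $e^{-CL}$-neighbourhood of $X$ is small and avoids Σ.

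For $q\in\mathcal C_{z_1}$, lift the path $\psi_{\vartheta a}(v(q))$, $0\le\vartheta\le1$, through $v$, starting at $q$. If $v(q)\notin X$, leave $q$ fixed. By Step 1 the lifts exist and stay in $\Pi_{3s}$. Over $X$, a Cauchy estimate for the inverse branches gives $|v'|\ge e^{-CL}$.

We obtain closed contours that depend continuously on $a$ and have length at most $e^{CL}$. On them,
$$|z_1e^a-v|=|\psi_a(z_1)-\psi_a(v(q))|\ge e^{-CL}.$$
Integration over these contours continues $S$ to an $e^{-CL}$-neighbourhood of each point $(z_1e^a,0)$, with $|S|\le e^{CL}$. The continuations for nearby $a$ agree by Cauchy's theorem. Cauchy estimates now bound Δ. ∎

Next we show that
$$\int_{\gamma'}\frac{|dz|}{|z|\varrho(z)}\le CN\log\frac{2L}N. \tag{19}$$
The complement of the set defining $m$ consists of at most $CN$ intervals, whose lengths $l_j$ have sum at most $CL$. So the part of $\gamma'$ where $m\ge1$ contributes at most $C\sum_j\log(2+l_j)$. By concavity this is at most $CN\log(2L/N)$.

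On the part where $m<1$, estimates (6) and (8) give $\int|dz|/|z|\le CN+C\log^+(t/r_*)\le CN$. By (9), $\int|dz|/d(z)\le CN$ on this part. This proves (19).

Decrease $r_0$ so that $r_0\le\min\{\sigma/4,r_1\}$. Apply the three circles theorem on the complex line through $0$ and $J(z^\sharp)$. By (17) and (18), there is $J'$ with $|J'|\le r_0$ and
$$|\Delta(z^\sharp,J')|\ge e^{-CL^2}.$$

The function ϱ is $\frac14$-Lipschitz for the length element $|dz|/|z|$. Choose successive points $z_j$ on $\gamma'$, from its initial point to $z^\sharp$, with steps of length $\varrho(z_j)/10$; the last step may be shorter. By (19) there are at most $CN\log(2L/N)$ of them.

Let $\mathsf m_j$ be the maximum of $|\Delta(z_je^a,J')|$ on $|a|\le\varrho(z_j)/4$, divided by the bound $e^{CL}$ of Lemma 4.4. In the variable $\log z$, the disc for $j+1$ lies within distance $\varrho(z_j)/2$ of $\log z_j$. The three circles theorem gives $\mathsf m_{j+1}\le\mathsf m_j^{1/2}$. The first disc lies in $|z|\le2r_1$. Hence
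$$\max_{|z|\le2r_1}|\Delta(z,J')|\ge\exp\big(-CL^2(2L/N)^{CN}\big).$$
This also holds if $\gamma'$ is empty.

By (17), one more use of the three circles theorem replaces the radius $2r_1$ by $r_0$, at the cost of a factor $CL$ in the exponent. Since $L\le(2L/N)^N$, we arrive at
$$\max_{|z|,|J|\le r_0}|\Delta|\ge\exp\big(-(2L/N)^{CN}\big).$$
Apply Lemma 2.5(i), after rescaling, to $e^{-CL}\Delta$ on $\{|z|,|J|<2r_0\}$. In view of (16) and $|T|\le e^{CL}$, this gives (ii). ∎

## 5. Construction of the tori and proof of the main results

Let $C_*$ and $C$ be the constants of Theorem 4.1. Fix $\beta\in(0,\frac12]$ so small that
$$\beta C_*\le\tfrac18,\qquad4C\beta\log(2/\beta)\le\alpha/8. \tag{20}$$
Then fix a large $\rho_0$. Consider a cell of level $\rho\ge\rho_0$, in the coordinates of Lemma 2.2. The image under Ψ of the real set $\mathcal U=\{|Y|\le2\}\times\mathbb T^n$ covers the cell times $\mathbb T^n$.

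### The discarded set

If the cell is not resonant, nothing is discarded. If it is $k$-resonant, fix a real $J$ with $|J|\le2$. Put $w=w_0+\sqrt\varepsilon J$ and $E=\bar{\mathsf H}-h_0(J)$. We discard a subset of the $(p,q)$-cylinder, as follows.

By uniform convexity in $p$, the set where $E$ lies in an interval of length $l$ has area at most $C\sqrt l$.

*(a) The case $\nu(J)<\rho^{-2-\beta}$.* Discard $\{E\le\nu+\rho^{-6}\}$. Its area is at most $C(\sqrt\nu+\rho^{-3})$.

*(b) The case $\nu(J)\ge\rho^{-2-\beta}$.* Take $N$ from Lemma 3.3, and set
$$L=4\log\rho,\qquad\eta=C\big(\sqrt\varepsilon\,\|\partial_wF_k(w)\|+\sqrt\varepsilon\,\nu+\rho^{-2}\big),\qquad\lambda=e^{C_*N}\eta^2 .$$
Discard the energies within λ of a critical value of $V(J,\cdot)$ on $\Pi_{4s}$.

For large $\rho_0$ we have $N\le\beta L$, so $\mu\le C/\rho\le e^{-C_*N}$. Also $\mu\nu\le\eta$ and $\eta\ge e^{-L}$. By (2), (3), Lemma 3.2(i) and a Cauchy estimate, $|\partial_JV|\le\eta$ on the complex unit ball about $J$. Thus Theorem 4.1, centred at $J$, applies to every retained oscillation. By (20),
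$$M\le(2/\beta)^{C\beta L}\le\rho^{\alpha/8}. \tag{21}$$
By (6) and (20), the discarded area is at most
$$CN\sqrt\lambda\le Ce^{C_*N}\eta\le C\nu^{-1/8}\eta .$$
Since $\nu\ge\rho^{-3}$, we have $\rho^{-2}\nu^{-1/8}\le\min\{\rho^{-3/2},\nu^{1/2}\}$. Lemmas 3.2(i) and 3.3 give $\|F_k(w)\|\le C\nu^{1/2}$, so $\nu^{-1/8}\le C\|F_k(w)\|^{-1/4}$.

Using (5), we find that in both cases the discarded area is at most
$$C\rho^{-3}+C\min\{\rho^{-1-\beta/2},e^{-s|k|}\}+C\sqrt\varepsilon\,\phi_k(w_0+\sqrt\varepsilon J). \tag{22}$$

### KAM tori in a cell

**Proposition 5.1.** *Apart from the discarded set and a set of measure at most $\rho^{-3}$, every point of $\mathcal U$ lies on a maximal KAM torus of $\mathsf H\circ\Psi$ of rank at least $n-1$.*

*Proof.* Formula (4) holds in every cell, so $\partial_Y^2\bar{\mathsf H}$ is uniformly positive definite. If $\Lambda=\{0\}$, Theorem 2.4 applies directly.

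Let $\Lambda=\mathbb Zk$. Complete $k$ to a unimodular integer matrix which, together with its inverse, has norm at most $C|k|^{n-1}$ [BC2, Lemma 2.2]. This gives linear symplectic coordinates with $q_1=k\cdot x$ and distortion at most $\rho^C$.

The term $\varepsilon^{-1/2}\omega(y_0)\cdot J$ of $\bar{\mathsf H}$ is linear in the conserved actions. It affects neither the action-angle map nor the Hessian. The rest of $\bar{\mathsf H}$ is $O(\rho)$, because $k\in\operatorname{Res}(\rho)$.

We check that Lemma 2.3 applies, with $R=\rho^C$, to the orbit of each retained point.

- In a non-resonant cell, $|\partial_p\bar{\mathsf H}|\ge1$ for $|Y|\le4$. So the orbit is a graph over $q$ contained in $|Y|\le3$.
- In a resonant cell the orbit stays in $|Y|<R_0/2$. Along it, $|\partial_p\bar{\mathsf H}|$, $|p-p_*|$ and $\sqrt{E-V}$ are comparable, and $\partial_q\bar{\mathsf H}=\partial_qV+O(|p-p_*|)$. Retained rotations satisfy $E-V\ge\rho^{-6}$. For retained oscillations we use Theorem 4.1(i).

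We obtain action-angle variables over a ball of radius $\rho^{-C}$, with analyticity widths $\rho^{-C}$. In them the Hamiltonian is $\mathsf e(I)+O(\exp(-\rho^{\alpha/2}))$, with $|\partial^2\mathsf e|\le\rho^C$.

*Rotations.* After a linear change of the actions, the tori are the graphs $Y(I,q)=I+u(I,q)\hat k$, where $u$ has zero average in $q$. Differentiate $\bar{\mathsf H}(Y(I,q),q)=\mathsf e(I)$ twice in a direction $X$:
$$\partial_X^2\mathsf e=\partial_Y^2\bar{\mathsf H}\;\partial_XY\cdot\partial_XY+\partial_p\bar{\mathsf H}\;\partial_X^2u .$$
Divide by $|\partial_p\bar{\mathsf H}|$ and average in $q$. The last term disappears, because $\partial_p\bar{\mathsf H}$ has constant sign. Since $\partial_XY$ has average $X$, we get $\partial_X^2\mathsf e\ge\rho^{-C}|X|^2$.

*Oscillations.* By Lemma 3.2(iii), the actions are $(S,J)$ up to a linear map of distortion at most $\rho^C$. By Theorem 4.1(ii) and (21), $|\det\partial^2\mathsf e|\ge\rho^{-C}\exp(-\rho^{\alpha/4})$ outside a set of actions of measure at most $\rho^C\exp(-\rho^{\alpha/8})$.

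In both cases, apply Theorem 2.4 to the remaining actions, with $R=\exp(2\rho^{\alpha/4})$. The tori obtained are homotopic to those of $\bar{\mathsf H}$, so they have rank $n$ or $n-1$.

Thus each retained point is the centre of a ball of radius $\rho^{-C}$ that these tori fill up to measure $\rho^C\exp(-\rho^{\alpha/8})$. At most $\rho^C$ such balls are needed to cover the retained set. The claim follows for large $\rho_0$. ∎

### Proof of Theorem 1.1

Measures in the original variables are $\varepsilon^{n/2}$ times those in the rescaled ones. All sums over ρ are dyadic.

By Lemma 2.1, the cells of level below $\rho_0$ contribute at most $C\varepsilon\rho_0^2$ to $\operatorname{meas}\mathcal N_\varepsilon$. The exceptional sets of Proposition 5.1 and the first term of (22) contribute at most
$$C\sum_{\rho\ge\rho_0}\varepsilon\rho^2\cdot\rho^{-3}\le C\varepsilon .$$
By the second part of Lemma 2.1, the second term of (22) contributes at most
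$$C\sum_{\rho\ge\rho_0}\sum_k|k|\,\varepsilon\rho\,\min\{\rho^{-1-\beta/2},e^{-s|k|}\}\le C\varepsilon\sum_{\rho\ge\rho_0}\rho^{-\beta/2}(\log\rho)^{n+1}\le C\varepsilon .$$

For the third term, fix $k$ and take the $k$-resonant cells of all levels together. Their centres are $\sqrt\varepsilon$-separated and lie within $C\sqrt\varepsilon$ of the Lipschitz graph $y_k(B_k)$. So the balls $|w-w_0|\le2\sqrt\varepsilon$ have bounded overlap. By Lemma 3.1(ii), the total contribution is at most
$$C\sum_k\sum_{\text{cells}}\varepsilon^{n/2}\sqrt\varepsilon\int_{|J|\le2}\phi_k(w_0+\sqrt\varepsilon J)\,dJ\le C\varepsilon\sum_k\int_{B_k}\phi_k\,dw\le C\varepsilon .$$
This proves Theorem 1.1. Corollary 1.2 follows by taking $\varepsilon=R^{-2}$. ∎

### Proof of Theorem 1.3

Only the lower bound remains. We use the tori near an elliptic point of a doubly resonant average; these are described in [MNT, §3].

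Let $\bar f(x_1,x_2)$ be the average of $f$ over the other angles. We require $\bar f$ to have a non-degenerate local minimum at which the equilibrium of $\frac12(y_1^2+y_2^2)+\bar f$ has no resonance of order at most 4, and has a Birkhoff normal form with invertible Hessian in the actions.

This condition is open. It is dense because trigonometric polynomials realise all 4-jets. Indeed, one first adjusts the Hessian at a minimum. One then adds a small multiple of $\xi_1^4+\xi_2^4$ to the jet, where $\xi_1,\xi_2$ are principal axes. This adds a multiple of an invertible diagonal matrix to the Hessian of the normal form.

Take $y_0=(0,0,\hat y)$ with $|\hat y|\le\frac12$ and $|\hat y\cdot\ell|\ge c|\ell|^{-\tau}$ for all $\ell\in\mathbb Z^{n-2}\setminus\{0\}$. Such $\hat y$ form a set of positive measure. We can therefore choose at least $c\varepsilon^{-(n-2)/2}$ of them that are $4\sqrt\varepsilon$-separated. For $n=2$, take $y_0=0$.

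Lemma 2.2, with $\Lambda=\mathbb Z^2\times\{0\}$ and $\rho=c\varepsilon^{-1/2}$, gives
$$\mathsf H\circ\Psi=\varepsilon^{-1/2}y_0\cdot Y+\tfrac12|Y|^2+\bar f(x_1,x_2)+O(\varepsilon).$$
Pass to Birkhoff action-angle variables in the first two degrees of freedom. Restrict to $I_1,I_2\in[a,2a]$ and $|Y_j|\le a$ for $j\ge3$. Divide the actions by $a$ and the Hamiltonian by $a^2$. The result is an integrable Hamiltonian with a fixed invertible Hessian, plus $O(a^{1/2}+\varepsilon a^{-2})$.

Fix $a$ small. For small ε, Theorem 2.4 shows that half of this region lies on maximal KAM tori. On them $(x_1,x_2)$ stays in a small disc, so their rank is $n-2$.

Distinct maximal KAM tori are disjoint, since each is the closure of any of its orbits. Hence these tori lie in $\mathcal N_\varepsilon$. Each $y_0$ contributes measure at least $c\varepsilon^{n/2}$, and the total is at least $c\varepsilon$. ∎

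## Appendix. Proofs of the auxiliary lemmata

### Proof of Lemma 2.2

Put $K=\rho^\alpha$. For $|Y|<4R_0$, $\ell\notin\Lambda$ and $|\ell|\le K$,
$$|\partial\mathsf h(Y)\cdot\ell|\ge\rho|\ell|^{-\tau}-C|\ell|\ge\tfrac12\rho|\ell|^{-\tau}.$$
Consider a Hamiltonian $\mathsf h+Z+F$ with $Z=\pi_\Lambda Z$. Split $F=\pi_\Lambda F+F^\flat+F^\sharp$, where $F^\flat$ and $F^\sharp$ contain the modes outside Λ with $|\ell|\le K$ and $|\ell|>K$ respectively. Solve $\{\mathsf h,\chi\}=-F^\flat$ mode by mode. The flow $\Phi^t$ of χ satisfies
$$(\mathsf h+Z+F)\circ\Phi^1=\mathsf h+(Z+\pi_\Lambda F)+F^+,\qquad F^+=F^\sharp+\int_0^1\{Z+F-(1-t)F^\flat,\chi\}\circ\Phi^t\,dt .$$

In the first step take $Z=0$ and $F=\mathsf H-\mathsf h=f(y_0+\sqrt\varepsilon Y,x)+O(\varepsilon)$. By (2), $\varepsilon=O(\rho^{-2})$ and $\partial_YF=O(1/\rho)$. With a fixed loss of domain, the exponential decay of the coefficients absorbs all powers of $|\ell|$. So
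$$\partial_x\chi=O(\rho^{-1}),\qquad\partial_Y\chi=O(\rho^{-2}),\qquad\partial_YF^\flat=O(\rho^{-1}).$$
Hence $F^+=O(\rho^{-2})$ on $|Y|<2R_0$, $|\operatorname{Im}x|<24s$.

Now make $\lceil\sqrt K\rceil$ further steps, each losing $c/\sqrt K$ in both widths. In each of them $|\chi|\le CK^{n+\tau}\rho^{-1}\sup|F|$, and $Z$ remains bounded. Since $K^{n+\tau+1}=\rho^{1/2}$, Cauchy estimates give
$$\sup|F^+|\le C\big(\rho^{-1/2}+K^ne^{-c\sqrt K}\big)\sup|F|\le e^{-1}\sup|F| .$$
The corrections to $Z$ sum to $O(\rho^{-2})$, and the displacements sum to $O(1/\rho)$. The final remainder is at most $e^{-\sqrt K}$. ∎

### Proof of Lemma 2.3

Cut Γ into $R^C$ arcs of length at most $R^{-C}$. Near each arc, the implicit function theorem expresses one of $p_1,q_1$ holomorphically in terms of the other and of $(F,\hat p)$, on a polydisc of radius $R^{-C}$. There the time form $dt=dq_1/\partial_{p_1}F=-dp_1/\partial_{q_1}F$ has a coefficient of modulus between $R^{-C}$ and $R^C$.

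Since $(F,\hat p)$ is conserved, one polydisc in these variables serves for all arcs, and the transit times add. Hence the period $\mathcal T$, and the solution issuing from a fixed transversal segment, are holomorphic on this polydisc, for times within $R^{-C}$ of $[0,\mathcal T]$. Their derivatives are bounded by $R^C$. We have $|\partial I_1/\partial F|=\mathcal T/2\pi\ge R^{-C}$, so $F$ is a holomorphic function of the actions on a ball of radius $R^{-C}$.

The action-angle map sends $(I,\varphi)$ to the point reached at time $t=\varphi_1\,\partial F/\partial I_1$, with
$$\hat q=\hat\varphi+\int_0^t\big(\partial_{\hat p}F-\langle\partial_{\hat p}F\rangle\big)\,dt',$$
where $\langle\cdot\rangle$ is the time average. It is therefore holomorphic, with derivative at most $R^C$. Shrinking the widths by a power of $R$ gives the stated inclusion. ∎

### Proof of Lemma 3.1

(i) This is the Bautin ideal argument, as used in [FY]. The functions $c_j(w)=f_{jk}(y_k(w))$, $j\ne0$, are bounded by $e^{-32s|j|}$ on a fixed complex neighbourhood $U$ of $B_k$. At any $w_*\in B_k$, the ideal of their germs is generated by those with $|j|\le j_0$, for some $j_0$.

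We use Cartan's division theorem with bounds [GR, Ch. II, §D]. It gives a neighbourhood $U'$ of $w_*$ and a constant $C$ with this property: every bounded holomorphic function $c$ on $U$ whose germ lies in the ideal can be written on $U'$ as $\sum_{0<|i|\le j_0}g_ic_i$, with $|g_i|\le C\sup_U|c|$. So for real $w\in U'$,
$$|c_j(w)|\le Ce^{-32s|j|}\max_{0<|i|\le j_0}|c_i(w)|\le Ce^{-32s|j|}\max_{q\in\mathbb R}|F_k(w,q)| .$$
Multiply by $e^{8s|j|}$, sum over $j$, and use the compactness of $B_k$.

(ii) By (3), homogeneity and Fubini's theorem, it suffices to prove the following. If $F$ maps an interval of length at most 1 to a Banach space and has $C^2$ norm at most 1, then $\int\|F'\|\,\|F\|^{-1/4}\le C$.

Let $0<\xi\le1$. Cut the interval into at most $2\xi^{-1/2}$ pieces of length at most $\sqrt\xi$. On one piece, let $a$ be the value of $\|F'\|$ at an endpoint.

If $a\le2\sqrt\xi$, the integral of $\|F'\|$ over the piece is at most $3\xi$. Otherwise $\|F'\|\le\frac32a$ and $\|F(x)-F(x')\|\ge\frac12a|x-x'|$ on the piece. Then the set $\{\|F\|\le\xi\}$ has length at most $4\xi/a$ there, and the integral over it is at most $6\xi$.

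Thus $\int_{\{\|F\|\le\xi\}}\|F'\|\le12\sqrt\xi$. Summing over $\xi=2^{-j}$ with weights $\xi^{-1/4}$ gives the claim. ∎
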